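\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\F{{\mathbb F}}\def\P{{\mathbb P}}\def\A{{\mathbb A}}
\def\O{{\mathcal O}}\def\BB{{\mathcal B}}\def\FF{{\mathcal F}}\def\NN{{\mathcal N}}
\def\p{{\mathfrak p}}\def\PP{{\mathfrak P}}\def\m{{\mathfrak m}}\def\g{{\mathfrak g}}\def\jj{{\mathfrak j}}
\def\GL{{\rm GL}}\def\Disc{{\rm Disc}}\def\Aut{{\rm Aut}}\def\Vol{{\rm Vol}}\def\Spec{{\rm Spec}}\def\Pf{{\rm Pf}}
\def\Res{\mathop{\rm Res}}\def\e{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\title{The Dirichlet series of discriminants of quintic extensions of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Fix a number field $k$ of degree $d$, with $r_1$ real and $r_2$ complex places. For an \'etale $k$-algebra $K$, let $\Delta(K)$ be the norm of its relative discriminant. Let $N_5(k,X)$ count the isomorphism classes of quintic field extensions $K/k$ with $\Delta(K)\le X$. Bhargava~\cite{B} proved that $N_5(\Q,X)/X$ tends to an explicit positive limit. Bhargava, Shankar and Wang~\cite{BSW} extended this to the $S_5$-extensions of any $k$, for which the limit is
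\[
c_5(k)=\frac12\Res_{s=1}\zeta_k(s)\,\Bigl(\frac{13}{60}\Bigr)^{r_1}\Bigl(\frac1{120}\Bigr)^{r_2}\prod_\p\bigl(1+N\p^{-2}-N\p^{-4}-N\p^{-5}\bigr).
\]
Far less is known about the remainder. Over $\Q$, Shankar and Tsimerman~\cite{ST} bounded it by $O(X^{399/400+\e})$, and Ellenberg, Pierce and Wood~\cite{EPW} refined their argument to reach the exponent $199/200$. For $k\neq\Q$ we know of no power saving.

In this article we continue the generating series of quintic fields to the half-plane ${\rm Re}\,s>9/10$, over every base field. We write $s=\sigma+it$ throughout.

\begin{theorem}\label{t1}
Let $k$ be any number field. The series $F(s)=\sum_K\Delta(K)^{-s}$, taken over the quintic field extensions of $k$ up to isomorphism, extends meromorphically to $\sigma>9/10$. Its only pole there is a simple pole at $s=1$, with residue $c_5(k)$. For $9/10+\e\le\sigma\le1$ and $|t|\ge1$ we have $F(s)\ll|t|^{20d(1-\sigma)+\e}$.
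\end{theorem}

This yields an error term for smoothed counts whose exponent does not depend on $k$. It also yields a power saving for the sharp count over every $k$.

\begin{theorem}\label{t2}
Let $\phi\in C_c^\infty(0,\infty)$, or let $\phi(u)=\max(1-u,0)^{2d}$. Then
\[
\begin{array}{rrcl}
{\rm(a)}&\displaystyle\sum_K\phi\bigl(\Delta(K)/X\bigr)&=&\displaystyle c_5(k)\,X\int_0^\infty\phi(u)\,du+O\bigl(X^{\frac9{10}+\e}\bigr);\\[.15in]
{\rm(b)}&N_5(k,X)&=&c_5(k)\,X+O\bigl(X^{1-\frac1{20d+1}+\e}\bigr).
\end{array}
\]
\end{theorem}

We can also prescribe completions, uniformly. Give an \'etale $k_v$-algebra $K$ the mass $m_v(K)=|\Disc K|_v/|\Aut K|$, where the numerator is $1$ if $v$ is infinite. Let $m_v$ be the total mass of the algebras of degree five.

\begin{theorem}\label{t3}
Let $S'$ be a finite set of places, and let $Q$ be the product of the norms of its finite members. For each $v\in S'$ fix a quintic \'etale $k_v$-algebra $\Sigma_v$. Theorem~\ref{t2} holds for the fields with $K\otimes k_v\cong\Sigma_v$ for all $v\in S'$, after two changes. The constant $c_5(k)$ becomes
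\[c(\Sigma)=c_5(k)\prod_{v\in S'}m_v(\Sigma_v)/m_v,\]
and the error terms in {\rm(a)} and {\rm(b)} are multiplied by $Q^{12/5}$ and $Q^{24/(20d+1)}$ respectively. The implied constants depend only on $k$, $\phi$ and $\e$.
\end{theorem}

By analogy with cubic fields~\cite{BST,TT} and quartic fields~\cite{ST2}, one expects a second main term of order $X^{5/6}$. We do not prove this, and we do not obtain the exponent $9/10$ for the sharp count.

Our method belongs to the zeta function program of Wright and Yukie~\cite{WY}, which extends the work of Datskovsky and Wright~\cite{DW} on cubic extensions. Kable and Yukie~\cite{KY} used it to prove $N_5(\Q,X)\ll X^{1+\e}$. As explained in \cite[\S1]{B}, it has faced two obstacles in degree five. One must determine the principal part of the zeta function, and one must pass from all orders to maximal orders.

We avoid the first obstacle. Following Sato and Shintani~\cite{SS}, we use a differential operator to remove the singular terms from Poisson summation. This confines the poles to the zeros of the $b$-function; the same principle is used for quartic rings in~\cite{ST2}. The residue at $s=1$ is then supplied by~\cite{BSW}.

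The new contribution is a solution of the second problem. At a prime of norm $q$, we write the constant function on the local \'etale algebras as a combination of orbital integrals of functions with small Fourier transforms. As in the cubic sieves of \cite{BST,BTT}, the leading correction counts suborders of index $q$ in a larger ring. We show that this count is given, on maximal rings, by a sum of lattices which is self-dual with conductor $q^{16}$. The convexity bound then leads to a sum of the shape $\sum_q q^{-2\sigma+8(1-\sigma)}$, which converges exactly for $\sigma>9/10$. To go further by this route one would need cancellation in that sum, or a subconvex bound. The other corrections are controlled by the log canonical threshold of the discriminant and by test functions built from Moy--Prasad lattices~\cite{MP}.

Section~2 proves the convexity bound. Section~3 carries out the sieve and deduces Theorems~1--3.

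\section{On the zeta functions of quadruples of $5\times5$ skew-symmetric matrices}

For $n=5$, let $V$ be the space of quadruples $(A,B,C,D)$ of $5\times5$ skew-symmetric matrices. Let $G$ be the quotient of $\GL_4\times\GL_5$ by the scalars $(\lambda^2,\lambda^{-1})$, which act trivially. To remove the algebras that are not fields we also need the pairs $(G,V)$ for $n=2,3,4$ listed in \cite[Table 1]{BSW}. Their spaces are the line, binary cubic forms, and pairs of ternary quadratic forms.

Put $r=\dim V=\dim G$, so that $r=1,4,12,40$ for $n=2,3,4,5$. The discriminant on $V$ has degree $r$, and $\Disc(gx)=\chi(g)\Disc(x)$, where $\chi(g)$ is the determinant of $g$ on $V$. The standard symmetric pairing on $V$ satisfies $[gx,g^\iota y]=[x,y]$, where $\iota$ is the inverse transpose. We use it to define Fourier transforms and the operator $\Disc(\partial)$. We quote three facts.

\begin{itemize}
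\item[(F1)] Over a field of characteristic zero, the orbits with nonzero discriminant correspond to the \'etale algebras $K$ of degree $n$. The stabilizer of a point of the orbit $V_K$ is $\Aut K$. See \cite{WY}.

\item[(F2)] We have $\Disc(\partial)\Disc^{s-1}=\BB(s)\Disc^{s-2}$ for a polynomial $\BB$ of degree $r$, all of whose zeros lie in
\[\textstyle\bigl\{\frac23,\frac7{10},\frac34,\frac56,\frac9{10},1,\frac{11}{10},\frac76,\frac54,\frac{13}{10},\frac43\bigr\}.\]
Here $\BB(s+2)$ is the $b$-function. See the table in \cite{Kim}; the case $n=5$ is due to Ozeki and Yano~\cite{YO}.

\item[(F3)] Let $\O$ be the ring of integers of $k_v$, with maximal ideal $\p$ (and $v\nmid2$ if $n=2$), and let $x\in V_K$. The cosets $G(\O)g$ with $gx\in V(\O)$ correspond to the orders $R\subset K$ equipped with a resolvent, and $\Disc(gx)$ generates the discriminant of $R$. Every order has a resolvent. It is unique unless $R/\p R$ has a maximal ideal of codimension one whose annihilator has dimension at least three. For $n\le3$ there is no resolvent to choose. This is Bhargava's parametrization~\cite{B4}, in the form given by O'Dorney \cite{OD1}, \cite[Theorem 1.2 and \S4]{OD2}.
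\end{itemize}

Fix a point $x_1\in V(\Q)$ in the split orbit, and a nondegenerate invariant symmetric form on $\g={\rm Lie}\,G$. Let $S$ be a finite set of places, depending only on $k$, which contains the infinite places and the divisors of $30\,\Disc(k)$. We take $S$ so large that the following hold outside it:
\begin{itemize}
\item $x_1$ and its stabilizer are integral, and $\Disc(x_1)$ is a unit;
\item both bilinear forms are perfect;
\item the Jacobian of $g\mapsto gx$ is a unit times $\Disc(x)$;
\item a fixed embedded resolution of $\{\Disc=0\}$ has good reduction.
\end{itemize}
Implied constants never depend on the place $v$.

Let $v$ be finite, of norm $q$, and give $G(\O)$ and $V(\O)$ volume one. For an \'etale $k_v$-algebra $K$ of degree $n$, let $\delta=\delta(K)$ be the valuation of its discriminant. For a Schwartz function $f$ on $V(k_v)$ and any $x\in V_K$, put
\[
I(f,K,s)=q^{\delta s}\int_{G(k_v)}f(gx)\,|\Disc(gx)|^s\,dg.
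\]
If $v\notin S$, there are $O(1)$ algebras $K$, each has $\delta\le n-1$, and a change of variables gives
\begin{equation}\label{jac}
I(f,K,s)=\frac{|\Aut K|}{q^{-r}|G(\F_q)|}\;q^{\delta s}\int_{V_K}f(x)\,|\Disc(x)|^{s-1}dx .
\end{equation}
The fraction in front is bounded above and below. For $v\in S$ the same formula holds with another constant.

Now fix an algebra $\Sigma_v$ at each infinite place, and a small $\e>0$. Let $f=\otimes f_v$ be a Schwartz function on the finite ad\`eles of $V$, with $f_v=1_{V(\O_v)}$ for almost all $v$. Writing $K_v=K\otimes k_v$, put
\begin{align*}
\xi(s,f)&=\sum_{K:\;K_v\cong\Sigma_v\ (v\mid\infty)}\frac{\Delta(K)^{-s}}{|\Aut K|}\prod_{v<\infty}I(f_v,K_v,s),\\
\NN(f)&=\sum_K\Delta(K)^{-1-\e}\prod_{v<\infty}I(|f_v|,K_v,1+\e),
\end{align*}
where $K$ runs over \'etale $k$-algebras of degree $n$. This section is devoted to the following bound.

\begin{theorem}\label{convex}
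Both sums converge, the first for $\sigma>1$, and $\BB(s)\xi(s,f)$ is entire. If $\sigma=-\e+\theta(1+2\e)$ with $0\le\theta\le1$, then
\[
\BB(s)\,\xi(s,f)\ll(1+|t|)^{r+\frac{rd}2(1+\e-\sigma)}\;\NN(f)^\theta\,\NN(\hat f)^{1-\theta},
\]
with an implied constant independent of $f$.
\end{theorem}

Subsections 2.1 and 2.2 give the local and global estimates needed for convergence. The functional equation is applied in Subsection 2.3.

\subsection{Counting local orders}

Let $v\notin S$. By (F3) we have $I(1_{V(\O)},K,s)=\sum_{m\ge0}a_mq^{-2ms}$, where $a_m=a_m(K)$ counts the orders of colength $m$ in $\O_K$ together with a resolvent.

\begin{lemma}\label{orders}
{\rm(a)} We have $a_0=1$. The number $a_1$ is the number of subschemes of length two in $\Spec(\O_K/\p\O_K)$, and $a_1\le10$. An order $R$ of colength one is Gorenstein. Moreover $\Spec(R/\p R)$ has $O(q)$ subschemes of length two, and at most $10$ if $K$ is unramified.

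{\rm(b)} We have $a_2\ll q$, and $a_2\ll1$ if $K$ is unramified.

{\rm(c)} For $m\ge1$ we have $a_m\ll m^rq^{\lfloor(\delta+2m)/3\rfloor}$.
\end{lemma}

\begin{proof}
Suppose that $R$ has more than one resolvent, and let $\m\subset R$ be the maximal ideal given by (F3). Then $(R:\m)/R$ has length at least three. So $\m$ is not invertible, and $(R:\m)=(\m:\m)\subset\O_K$. Hence $R$ has colength at least three. For $m\le2$, therefore, $a_m$ simply counts orders.

The suborders of colength one in any order $R$ are the rings $\O+\mathfrak a$, where $\mathfrak a\supset\p R$ is an ideal with $\dim_{\F_q}R/\mathfrak a=2$. The ideal $\mathfrak a$ is recovered as the conductor. These suborders thus correspond to the subschemes of length two in $\Spec(R/\p R)$. For $R=\O_K$ this scheme is curvilinear, so there are at most $\binom52=10$ of them.

After an unramified base change, an order of colength one arises by gluing two points or by collapsing a tangent vector. The maximal ideal at its singular point is generated by $(\pi_1,0),(0,\pi_2)$ in the first case and by $\pi_1^2,\pi_1^3$ in the second, where the $\pi_i$ are uniformizers. So the order has embedding dimension two. It is therefore Gorenstein, and its reduction has $O(q)$ subschemes of length two. If $K$ is unramified, only the first case occurs and the reduction is curvilinear. This proves (a).

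Let $R$ have colength two. The map $\Spec(\O_K/\p\O_K)\to\Spec R$ is not a closed immersion. So over the maximal unramified extension, $R$ lies in one of the at most ten orders $R_1$ of colength one. If $R_1$ is defined over $\O$, then (a) bounds the number of choices of $R$. Otherwise $R$ is the intersection of $R_1$ with a conjugate. This proves (b).

The log canonical threshold of $\Disc$ is minus the largest root of its Bernstein--Sato polynomial \cite[Theorem 10.6]{Kol}. By (F2) it is at least $2/3$. So the numerical data $(N_i,\nu_i)$ of our resolution satisfy $\nu_i\ge2N_i/3$. Denef's formula~\cite{Den} expresses the volume of $\{x\in V(\O):v(\Disc\, x)=j\}$ as a sum of $O((j+1)^r)$ terms, each of size $O(q^{-\sum k_i\nu_i})$ with $\sum k_iN_i=j$. This volume is therefore $O((j+1)^rq^{-\lceil2j/3\rceil})$. Take $j=\delta+2m$. By (\ref{jac}) at $s=1$, the quantity $a_mq^{-2m}$ is at most a constant times $q^\delta$ times this volume. This gives (c).
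\end{proof}

Summing over $m$, we obtain
\begin{equation}\label{tails}
\sum_{m\ge2}a_mq^{-9m/5}\ll\begin{cases}q^{-17/5}&(\delta=0),\\ q^{-12/5}&(\delta>0),\end{cases}
\qquad
\sum_{m\ge2}a_mq^{-2m}\ll\begin{cases}q^{-4}&(\delta=0),\\ q^{-3}&(\delta>0).\end{cases}
\end{equation}
In particular $I(1_{V(\O)},K,1)=1+O(q^{-2})$.

\subsection{Estimates on \'etale algebras}

By \cite[Theorems 1 and 2]{BSW}, there are $O(X)$ extensions of degree $n\le5$ with group $S_n$ and $\Delta(K)\le X$. For $n=5$, the number of these with the completions $\Sigma$ is asymptotic to $c(\Sigma)X$. We also need the other Galois groups.

\begin{lemma}\label{count}
{\rm(a)} There are $o(X)$ quintic fields with $\Delta(K)\le X$ whose Galois group is not $S_5$.

{\rm(b)} For $n\le5$ there are $O(X^{1+\e})$ \'etale algebras of degree $n$ with $\Delta(K)\le X$.
\end{lemma}

\begin{proof}
Part (a) is the argument of \cite[\S\S2.4, 3.2]{B}, carried over to $k$ as in \cite{BSW}. We give it because the theorems of \cite{BSW} are stated only for $S_5$.

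Let $\mathcal P$ be a finite set of places outside $S$. Define $\Phi=\otimes\Phi_v$ on $V(\A)$ as follows. The infinite component is a fixed nonnegative smooth function of compact support, equal to $1$ on a large ball. At finite places $\Phi_v=1_{V(\O_v)}$, except that for $v\in\mathcal P$ we remove the points with unit discriminant and splitting type $(1112)$. By (\ref{jac}) the removed set has volume $\gg1$. So $\int\Phi\to0$ as $|\mathcal P|\to\infty$.

Let $\lambda\ge1$ act by scaling at the infinite places. For $g\in G(k)\backslash G(\A)^1$ put
\[\Theta_\lambda(g)=\sum_x\Phi(\lambda^{-1}g^{-1}x),\]
summed over the $x\in V(k)$ that correspond to fields. A proper transitive subgroup of $S_5$ contains no transposition. Hence, by (F3), each field as in (a) with $\lambda^{40d}\le\Delta(K)\le2\lambda^{40d}$ contributes $\gg1$ to $\int\Theta_\lambda$.

By reduction theory we may take $g\in a(s_1,\dots,s_7)\Omega$. Here $\Omega$ is compact, and $a$ is the torus element of \cite[\S2.1]{B}, placed diagonally at infinity, with all $s_i\gg1$. The Haar measure is bounded by $h^d\,d^\times s$, where
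\[h=s_1^{-12}s_2^{-8}s_3^{-12}s_4^{-20}s_5^{-30}s_6^{-30}s_7^{-20}.\]
The points $x$ that are counted lie in a fixed lattice. All conjugates of a coordinate $y$ of $x$ are $O(w(y))$, where $w(y)$ is its weight under $\lambda a$. So $y\ne0$ forces $w(y)\gg1$, and then $y$ has $O(w(y)^d)$ possible values.

The proof of \cite[Lemma 10]{B} is valid over $k$. Thus $x$ falls into one of the cases of \cite[Table 1]{B}. Each case specifies a set $T_0$ of vanishing coordinates and a product $\pi$ of nonvanishing ones, and the weights of all coordinates outside $T_0$ are $\gg1$. The case therefore contains $O(W^d)$ points, where $W=w(\pi)\prod_{y\notin T_0}w(y)$. The table shows that in the monomial $Wh$ the exponent of $\lambda$ is at most $40$ and the exponent of every $s_i$ is negative. Hence $\lambda^{-40d}\Theta_\lambda$ is dominated by an integrable function independent of $\lambda$.

For fixed $g$, Poisson summation gives $\limsup_\lambda\lambda^{-40d}\Theta_\lambda(g)\le\int\Phi$. By Fatou's lemma, $\limsup_\lambda\lambda^{-40d}\int\Theta_\lambda\ll\int\Phi$, uniformly in $\mathcal P$. Letting $\mathcal P$ grow proves (a).

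For (b) it suffices to count fields. By class field theory, there are $O(X^{1/2+\e})$ cyclic cubic extensions. Likewise, a field $L$ of bounded degree has $O(|\Disc L|^{1/2+\e}N\mathfrak a^\e)$ quadratic extensions unramified outside an ideal $\mathfrak a$. So the quartic fields containing a quadratic extension $L$ of $k$ number
\[\ll\sum_L\Delta(L)^{1/2+\e}\bigl(X/\Delta(L)^2\bigr)^{1+\e}\ll X^{1+\e}.\]
The discriminant of an $A_4$-quartic field is a square, so it has $O(X^{1/2})$ possible values. Each value allows $O(X^\e)$ cyclic cubic resolvents $L$, and $\Delta(L)\le X$. The quartic field is determined by a quadratic extension of $L$ unramified outside its discriminant. This again gives $O(X^{1+\e})$.
\end{proof}

\subsection{The functional equation}

We now prove Theorem~\ref{convex}. Convergence follows from (\ref{tails}) and Lemma~\ref{count}(b). For a Schwartz function $\Phi=f\otimes\bigotimes_{v\mid\infty}\Phi_v$ on $V(\A)$, put
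\[
Z(\Phi,s)=\int_{G(\A)/G(k)}|\chi(g)|^s\sum_{x\in V(k),\ \Disc(x)\ne0}\Phi(gx)\,dg.
\]
Unfolding by (F1) gives, for certain positive constants $\gamma(K_v)$,
\begin{equation}\label{unfold}
Z(\Phi,s)=\sum_K\frac{\Delta(K)^{-s}}{|\Aut K|}\prod_{v<\infty}I(f_v,K_v,s)\prod_{v\mid\infty}\gamma(K_v)\int_{V_{K_v}}\Phi_v\,|\Disc|_v^{s-1}.
\end{equation}
So the integral converges absolutely for $\sigma>1$.

Suppose that $\Phi_v$ and $\hat\Phi_v$ both vanish on $\{\Disc=0\}$ at one infinite place. Then the sum over $x$ may be extended to all of $V(k)$, both for $\Phi$ and for $\hat\Phi$. Poisson summation gives
\[Z(\Phi,s)=Z_+(\Phi,s)+Z_+(\hat\Phi,1-s),\]
where $Z_+$ is the integral over $|\chi(g)|\ge1$. Each $Z_+$ converges absolutely for all $s$. Hence $Z(\Phi,s)$ is entire and bounded in vertical strips, and $Z(\Phi,s)=Z(\hat\Phi,1-s)$.

For each $v\mid\infty$ fix a nonzero $\phi_v\ge0$ in $C_c^\infty(V_{\Sigma_v})$. Given a real number $t_0$, take $\Phi_v=\phi_v|\Disc|_v^{-it_0}$ at all infinite places but one. At that place take
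\[\Phi_v=\Disc(\partial)\bigl(\Disc\cdot\phi_v|\Disc|_v^{-it_0}\bigr),\]
using the holomorphic operator if $v$ is complex. The Fourier transform of this function is a multiple of $\Disc$, so the previous paragraph applies. Integration by parts, (F2) and (\ref{unfold}) give
\[
Z(\Phi,s)=\gamma\,\BB(s)\,\xi(s,f)\prod_{v\mid\infty}\int\phi_v|\Disc|_v^{s-1-it_0},\qquad\gamma\ne0 .
\]
At $s=\sigma+it_0$ the last product is positive and independent of $t_0$. As $t_0$ is arbitrary, $\BB\xi$ is entire.

Put $\tau=1+|t_0|$. On the line $\sigma=1+\e$, formula (\ref{unfold}) gives $Z(\Phi,s)\ll\tau^r\NN(f)$. The function $\Phi_\infty=\otimes_{v\mid\infty}\Phi_v$ has fixed compact support in a real space of dimension $rd$, and its derivatives of order $j$ are $O(\tau^{r+j})$. By Cauchy--Schwarz and Plancherel,
\[\int|\hat\Phi_\infty|\,|\Disc|_\infty^\e\ll\tau^{r+rd/2+rd\e}.\]
So on the line $\sigma=-\e$ we have $Z(\Phi,s)\ll\tau^{r+rd(1/2+\e)}\NN(\hat f)$. Applying the three lines theorem at $\sigma+it_0$ completes the proof. $\Box$

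\section{The sieve to maximal orders and Theorems 1--3}

Let $v\notin S$. For a Schwartz function $f$ on $V(k_v)$, put
\[
\|f\|=\max_K\;q^{u(K)}I(|f|,K,1),
\]
where $u(K)$ is $1$ if $K$ is unramified and $0$ otherwise. The distinction reflects the fact that a global algebra has few ramified primes. By (\ref{jac}),
\begin{equation}\label{l1}
\|f\|\ll q^{n-1}\int|f|.
\end{equation}
For a series $c(s)=\sum c_jq^{-js}$ we write $|c|(\sigma)=\sum|c_j|q^{-j\sigma}$. Our sieve rests on the following local identity.

\begin{proposition}\label{local}
For each $v\notin S$ there is a set $\FF_v$ of $O(1)$ nonnegative Schwartz functions, with a power series $c_f(s)$ in $q^{-s}$ and bounded exponents $\alpha_f,\beta_f$ attached to each $f\in\FF_v$, such that:

{\rm(i)} $1=I(1_{V(\O)},K,s)+\sum_{f\in\FF_v}c_f(s)I(f,K,s)$ for every $K$;

{\rm(ii)} each $I(f,K,s)$ is a power series in $q^{-s}$, and $|\Disc|\le q^{2r}$ on the supports of $f$ and $\hat f$;

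{\rm(iii)} $\|f\|\ll q^{\alpha_f}$ and $\|\hat f\|\ll q^{\beta_f}$;

{\rm(iv)} $|c_f|(\sigma)\,q^{\alpha_f\sigma+\beta_f(1-\sigma)}\ll q^{-(\sigma-9/10)}$ for $\sigma\ge9/10$.
\end{proposition}

We construct the functions in Subsections 3.1 and 3.2, and prove the proposition in Subsection 3.3. It is applied in Subsections 3.4 and 3.5.

\subsection{A test function for each local algebra}

\begin{lemma}\label{fK}
For $v\notin S$ and each $K$ there is a Schwartz function $f_K\ge0$ such that $I(f_K,K',s)$ is $1$ for $K'\cong K$ and $0$ otherwise. It satisfies $\int|\hat f_K|\ll q^{r/2}$, and $|\Disc|\le q^{2r}$ on the supports of $f_K$ and $\hat f_K$.
\end{lemma}

\begin{proof}
Let $E$ be the splitting field of $K$, with maximal ideal $\PP\subset\O_E$, ramification index $e$ and Galois group $\Gamma$. The order of $\Gamma$ is prime to $q$. Choose $x\in V_K$ with $|\Disc(x)|=q^{-\delta}$, and write $x=gx_1$ with $g\in G(E)$.

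For $\gamma\in\Gamma$, the element $g^{-1}\gamma(g)$ fixes $x_1$, so it lies in $G(\O)$. Hence $\Gamma$ preserves the group $gG(\O_E)g^{-1}$ and the lattices $M={\rm Ad}(g)\g(\O_E)$ and $gV(\O_E)$. Let $J$ and $J^+$ be the fixed points of $\Gamma$ in this group and in its first congruence subgroup. Put
\[\jj=M^\Gamma,\qquad\jj^+=(\PP M)^\Gamma,\qquad L=(\PP\, gV(\O_E))^\Gamma.\]

The orbit map is \'etale at $x_1$ over $\O_E$. By Hensel's lemma, $h\mapsto hx$ is a $\Gamma$-equivariant bijection from the congruence subgroup onto $x+\PP\, gV(\O_E)$. Taking fixed points gives $J^+x=x+L$. In the same way $\jj^+x=L$, so $\Vol(L)=q^{-\delta}\Vol(\jj^+)$. Since $J$ preserves $L$, the set $Jx$ is a union of cosets of $L$.

The group $J$ consists of the $\O$-points of the fixed locus of $\Gamma$ in a Weil restriction. As $|\Gamma|$ is invertible, this locus is a smooth group scheme~\cite{Edi}, with Lie algebra $\jj$. Its special fibre has at least $(q-1)^r$ rational points. Hence $\Vol(J)\gg\Vol(\jj)$.

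Next, let $\Lambda$ be any $\Gamma$-stable $\O_E$-lattice in a space with a nondegenerate bilinear form defined over $k_v$. Then $(\PP\Lambda)^\Gamma$ is the trace of $\PP\Lambda$, and the different of $E$ is $\PP^{e-1}$. So the dual of $(\PP\Lambda)^\Gamma$ is $\p^{-1}(\Lambda^\vee)^\Gamma$. Applied to the self-dual lattice $M$, this gives $\Vol(\jj)\Vol(\jj^+)=q^{-r}$. Applied in $V$, it gives $L^\vee\subset\p^{-1}g^\iota V(\O_E)$, so that $|\Disc|\le q^{r+\delta}\le q^{2r}$ on $L^\vee$.

Take $f_K=c\,1_{Jx}$, with $c$ chosen so that $\int f_K(hx)\,dh=1$. Then $c\le\Vol(J)^{-1}$. The orbital integrals are as stated, because $|\Disc|=q^{-\delta}$ on $Jx$. The transform $\hat f_K$ is supported on $L^\vee$, and $\Vol(Jx)\ll q^{-\delta}\Vol(J)$. By Cauchy--Schwarz and Plancherel,
\[
\Bigl(\int|\hat f_K|\Bigr)^2\le\frac{c^2\,\Vol(Jx)}{\Vol(L)}\ll\frac1{\Vol(J)\Vol(\jj^+)}\ll q^r .
\]
\end{proof}

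By (\ref{l1}) we have $\|\hat f_K\|\ll q^\kappa$, where $\kappa=r/2+n-1$. Thus $\kappa=24$ for $n=5$, and $\kappa\le9$ for $n\le4$.

\subsection{Pencils with a common kernel}

In this subsection $n=5$. For $x=(A,B,C,D)$ write $x(z)=z_1A+z_2B+z_3C+z_4D$. A {\it flag} is a pair $(U,\ell)$ consisting of a plane $U\subset\F_q^4$ and a line $\ell\subset\F_q^5$. There are $\asymp q^8$ flags. For $x\in V(\O)$, let $\omega(x)$ be the number of flags such that $x(z)\ell\equiv0\pmod\p$ for all $z\in U$. Put $\omega=0$ outside $V(\O)$.

Thus $\omega$ is a sum of characteristic functions of lattices, one for each flag. Each lattice is a $G(\O)$-translate of the lattice $\Lambda$, of index $q^8$, on which the first rows of $A$ and $B$ vanish modulo $\p$.

\begin{lemma}\label{dual}
We have $\hat\omega\ge0$ and $I(\hat\omega,K,s)=q^{16s-8}I(\omega,K,s)$.
\end{lemma}

\begin{proof}
The transform of $1_\Lambda$ is $q^{-8}1_{\Lambda^\vee}$. In $\Lambda^\vee$ the first rows of $A$ and $B$ lie in $\p^{-1}$, and the remaining independent entries lie in $\O$. Let $\pi$ generate $\p$, and let $g=(1,{\rm diag}(\pi,1,1,1,1))$. Then $g\Lambda^\vee$ is the sublattice of $V(\O)$ on which the first rows of $C$ and $D$ vanish modulo $\p$. This is a $G(\O)$-translate of $\Lambda$, and $|\chi(g)|=q^{-16}$. Now sum over the flags.
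\end{proof}

\begin{lemma}\label{pairs}
Let $x\in V(\O)\cap V_K$, with $v(\Disc\,x)=\delta+2m$. If $m=0$, then $\omega(x)=a_1(K)$. If $m=1$, then $\omega(x)\ll q$, and $\omega(x)\le10$ when $K$ is unramified.
\end{lemma}

\begin{proof}
Let $\Pf(z)$ be the vector of signed $4\times4$ sub-Pfaffians of $x(z)$, so that $x(z)\Pf(z)=0$. Let $Z_x\subset\P^3_\O$ be its zero scheme. By Casnati's theorem (\cite{Cas}; see also \cite[\S3]{LVW}), the spectrum of any Gorenstein quintic $\O$-algebra is isomorphic to $Z_y$ for some $y\in V(\O)$.

The discriminant of this algebra is $\Disc(y)$ up to a unit. Indeed, on the open subset of $V$ where $Z_y$ is finite, both discriminants vanish exactly on the irreducible hypersurface $\Disc=0$. The first vanishes simply, since a simply ramified algebra has discriminant of valuation one. Distinct orders of $K$ come from distinct cosets. So by Lemma~\ref{orders}, the orders of colength $m\le1$ account for all $a_m$ cosets. Hence $Z_x\cong\Spec R$ for an order $R$ of colength $m$.

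Reduce modulo $\p$. By Lemma~\ref{orders}(a), it suffices to match the flags counted by $\omega(x)$ with the subschemes of length two in the finite scheme $Z_x$. Given such a flag, we may take $\ell=\langle e_1\rangle$. Four of the Pfaffians then vanish on $U$. The fifth does not, because $Z_x$ is finite. So $Z_x$ meets the line $\P(U)$ in a subscheme of length two.

Conversely, a subscheme of length two spans a line $\P(U)$, on which it is defined by a quadratic form $P$. On $U$ we have $\Pf(z)=P(z)u$ for a constant vector $u\ne0$. Hence $x(z)u=0$ on $U$. The generic $x(z)$ on $U$ has rank four, so $\ell=\langle u\rangle$ is the only possible line.
\end{proof}

On more singular points $\omega$ can be large, and we need the following bound.

\begin{lemma}\label{large}
We can write $\omega=\omega'+\omega''$ with $\omega',\omega''\ge0$, where $\omega'\ll q^2$ everywhere and $\int\omega''\ll q^{-5}$.
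\end{lemma}

\begin{proof}
The flags counted by $\omega(x)$ are the rational points of a subscheme of ${\rm Gr}(2,4)\times\P^4$, defined by equations of bounded degree. Let $\omega'(x)$ count those at which the tangent space has dimension at most two. They lie on components of dimension at most two, so $\omega'\ll q^2$ by B\'ezout's theorem.

It remains to show that, for a random $x\in\Lambda/\p V(\O)$, the tangent space at the standard flag has dimension at least three with probability $O(q^{-5})$. On $\F_q^5/\ell$ we have independent random alternating forms $A,B$ and linear forms $Ce_1,De_1$. The tangent space consists of the solutions $(u,y_1,\dots,y_4)$, with $u\in\F_q^5/\ell$, of
\[
Au+y_1Ce_1+y_2De_1=0,\qquad Bu+y_3Ce_1+y_4De_1=0 .
\]
Let $\rho$ be the rank of the pair $Ce_1,De_1$, and let $W$ be its common kernel, of dimension $4-\rho$. Put $H=\{u:A(u,W)=B(u,W)=0\}$. The tangent space has dimension $2(2-\rho)+\dim H$.

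If $\rho=2$, we need $\dim H\ge3$. Then $H$ meets $W$, so $A$ and $B$ vanish on $W\times W$. This is two conditions. Also one of the $q+1$ lines in the quotient by $W$ must satisfy four more conditions. The probability is $O(q^{-5})$.

The case $\rho=1$ has probability $O(q^{-3})$, and we then need $H\ne0$. Each of the $O(q^2)$ lines in $W$ lies in $H$ with probability $q^{-4}$. Each of the $O(q^3)$ other lines does so with probability $q^{-6}$. The total is again $O(q^{-5})$.

Finally, $\rho=0$ has probability $q^{-8}$.
\end{proof}

\subsection{Proof of Proposition~\ref{local}}

For $n\le4$, let $\FF_v$ consist of the functions $f_K$, with coefficients $1-I(1_{V(\O)},K,s)$.

For $n=5$, write $\omega=\omega^\flat+\omega^\sharp$, where $\omega^\flat$ equals $\omega$ where $\omega\le10$ and is zero elsewhere. Let $\FF_v$ consist of $\omega$, $\omega^\sharp$ and the $f_K$. Give them the respective coefficients
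\[-q^{-2s},\qquad q^{-2s},\qquad c_K(s)=1-I(1_{V(\O)},K,s)+q^{-2s}I(\omega^\flat,K,s).\]
Then (i) and (ii) are clear in both cases.

By Lemma~\ref{pairs}, the constant term of $I(\omega^\flat,K,s)$ is $a_1$. So the terms of $c_K$ in $1$ and $q^{-2s}$ cancel, and
\begin{equation}\label{cK}
|c_K|(\sigma)\le\sum_{m\ge2}(a_m+10a_{m-1})q^{-2m\sigma}.
\end{equation}

We next bound $I(\omega^\sharp,K,1)$. By Lemma~\ref{pairs}, the points with $m=0$ contribute nothing. Those with $m=1$ contribute $O(q^{-1})$, and nothing if $K$ is unramified. By Lemma~\ref{large} and (\ref{jac}), those with $m\ge2$ contribute
\[\ll q^2\sum_{m\ge2}a_mq^{-2m}+q^{\delta-5}.\]
By (\ref{tails}), the total is $O(q^{-2})$ for unramified $K$ and $O(q^{-1})$ for ramified $K$. Thus $\|\omega^\sharp\|\ll q^{-1}$. It follows that $I(\omega,K,1)\ll1$. Hence $\|\omega\|\ll q$, and $\|\hat\omega\|\ll q^9$ by Lemma~\ref{dual}.

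Since $\int\omega\ll1$ and $\omega\ll q^8$, Lemma~\ref{large} gives $\int\omega^2\ll q^3$. The transform of $\omega^\sharp$ is supported on $\p^{-1}V(\O)$, so by Cauchy--Schwarz its $L^1$ norm is $O(q^{20+3/2})$. By (\ref{l1}), $\|\widehat{\omega^\sharp}\|\ll q^{26}$.

Together with (\ref{tails}), (\ref{cK}) and Lemma~\ref{fK}, these bounds give Table~1, and hence (iii).

\begin{center}
\begin{tabular}{|c|l|c|c|c|}\hline
$n$&$f$&$|c_f|(9/10)\ll$&$\alpha_f$&$\beta_f$\\ \hline\hline
$5$&$\omega$&$q^{-9/5}$&$1$&$9$\\ \hline
$5$&$\omega^\sharp$&$q^{-9/5}$&$-1$&$26$\\ \hline
$5$&$f_K$, $K$ unramified&$q^{-17/5}$&$1$&$24$\\ \hline
$5$&$f_K$, $K$ ramified&$q^{-12/5}$&$0$&$24$\\ \hline
$\le4$&$f_K$&$q^{-9/5}$&$1$&$9$\\ \hline
\end{tabular}

\smallskip{\bf Table 1.} The local corrections.
\end{center}

In every row, $|c_f|(9/10)\,q^{(9\alpha_f+\beta_f)/10}\ll1$. This is (iv) at $\sigma=9/10$. It follows for larger $\sigma$, because $c_f$ has no constant term and $\beta_f\ge\alpha_f$. $\Box$

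\subsection{The sieve}

Let $\Sigma=(\Sigma_v)_{v\in S'}$ be a collection of local algebras of degree $n$, and let $Q$ be as in Theorem~\ref{t3}. By splitting into boundedly many cases, we may assume that $S'\supset S$. Put
\[
E_n(s,\Sigma)=\sum_K\frac{\Delta(K)^{-s}}{|\Aut K|},
\]
summed over the \'etale $k$-algebras of degree $n$ with these completions.

At a finite $v\in S'$ we use the function $f_{\Sigma_v}$. For $v\notin S$ it is given by Lemma~\ref{fK}. For $v\in S$ we take a multiple of $1_{G(\O)x}$, where $x\in V_{\Sigma_v}$ has $|\Disc(x)|=q^{-\delta}$, normalized to have the orbital integrals described in that lemma.

Let $\FF$ be the set of products $f=\otimes f_v$ with these components on $S'$, with $f_v\in\FF_v$ for finitely many $v\notin S'$, and with $f_v=1_{V(\O_v)}$ elsewhere. Let $c_f(s)$ and $|c_f|(\sigma)$ be the products of the corresponding local quantities. Multiplying the identities (i) gives, at least formally,
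\begin{equation}\label{expand}
E_n(s,\Sigma)=\sum_{f\in\FF}c_f(s)\,\xi(s,f).
\end{equation}

\begin{lemma}\label{holder}
Fix $\sigma_0>9/10$, and let $\e$ be sufficiently small. For $\sigma_0\le\sigma\le1+\e$, with $\theta$ as in Theorem~\ref{convex}, we have
\[
\sum_{f\in\FF}|c_f|(\sigma)\,\NN(f)^\theta\NN(\hat f)^{1-\theta}\ll Q^{\kappa(1-\sigma)+O(\e)}.
\]
\end{lemma}

\begin{proof}
By (ii), replacing $1$ by $1+\e$ increases the orbital integrals of $f_v$ and $|\hat f_v|$ by a factor of at most $q_v^{3r\e}$. Define
\[\lambda(f)=\prod q_v^{-\alpha_{f_v}-4r\e},\qquad\mu(f)=\prod q_v^{-\beta_{f_v}-4r\e},\]
where the products run over the places $v\notin S'$ with $f_v\in\FF_v$. We sum over $f$ inside the sum over $K$ that defines $\NN$. By (iii),
\[
\sum_f\lambda(f)\NN(f)\ll\sum_K\Delta(K)^{-1-\e}\prod_{v\notin S'}\bigl(1+O(q_v^{-2})+O(q_v^{-u(K_v)-\e})\bigr).
\]
The unramified places contribute a bounded factor, and each ramified place contributes $O(1)$. So the product is $O(\Delta(K)^{\e/2})$, and the sum is $O(1)$ by Lemma~\ref{count}(b).

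The same argument gives $\sum_f\mu(f)\NN(\hat f)\ll Q^{\kappa+O(\e)}$, since each $v\in S'\setminus S$ now contributes $O(q_v^{\kappa+3r\e})$. Finally, $\theta=\sigma+O(\e)$, so (iv) gives $|c_f|(\sigma)\ll\lambda(f)^\theta\mu(f)^{1-\theta}$. The lemma follows from H\"older's inequality.
\end{proof}

The case $\theta=1$ shows that (\ref{expand}) is valid and absolutely convergent for $\sigma>1$. By Theorem~\ref{convex} and Lemma~\ref{holder}, the series $\sum_fc_f(s)\BB(s)\xi(s,f)$ converges locally uniformly on $\sigma>9/10$. By (F2), the only zero of $\BB$ with $9/10<\sigma\le1$ is $s=1$. We have proved the following.

\begin{proposition}\label{etale}
For $2\le n\le5$, the function $E_n(s,\Sigma)$ is meromorphic on $\sigma>9/10$, with no pole other than $s=1$. For $\sigma_0\le\sigma\le1+\e$ and $|s-1|\ge\e$,
\[
E_n(s,\Sigma)\ll\bigl((1+|t|)^{rd/2}Q^\kappa\bigr)^{1-\sigma+O(\e)}.
\]
\end{proposition}

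\subsection{Proofs of Theorems 1--3}

We carry the local conditions throughout, so that Theorem~\ref{t3} is proved along with the other two. Let $F(s,\Sigma)$ be the part of $F(s)$ formed by the fields with the completions $\Sigma$.

\medskip\noindent{\bf Proof of Theorem 1:}
Write $[K]$ for the class of $(K_v)_{v\in S'}$ in the monoid of collections of local algebras under direct product. Every \'etale algebra factors uniquely into fields, so
\[
\sum_{K\text{ \'etale}}\frac{\Delta(K)^{-s}}{|\Aut K|}[K]=\exp\Bigl(\sum_{K\text{ a field}}\frac{\Delta(K)^{-s}}{|\Aut K|}[K]\Bigr).
\]
Let $H(s)$ be the part of $E_5(s,\Sigma)$ coming from algebras that are not fields. Taking logarithms expresses $H$ as a combination, with bounded coefficients, of $O(Q^\e)$ products $\prod_iE_{n_i}(s,\Sigma_i)$. Here $\sum n_i=5$, each $n_i\le4$, and $E_1=1$. In each product the values of $r$ add up to at most $12$, and those of $\kappa$ to at most $9$. So $H$ is meromorphic on $\sigma>9/10$ with no pole other than $s=1$. In the range of Proposition~\ref{etale},
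\begin{equation}\label{H}
H(s)\ll\bigl((1+|t|)^{6d}Q^9\bigr)^{1-\sigma+O(\e)}.
\end{equation}

The series $E_5-H$ differs from $F(s,\Sigma)$ only in the weights of the cyclic quintic fields. By class field theory there are $O(X^{1/4+\e})$ of these, so they may be ignored. Hence $F(s,\Sigma)$ is meromorphic on $\sigma>9/10$, has no pole other than $s=1$, and satisfies
\begin{equation}\label{F}
F(s,\Sigma)\ll\bigl((1+|t|)^{20d}Q^{24}\bigr)^{1-\sigma+O(\e)}.
\end{equation}
By \cite{BSW} and Lemma~\ref{count}(a), the partial sums of its coefficients are asymptotic to $c(\Sigma)X$. So the pole is simple, with residue $c(\Sigma)$. $\Box$

\medskip\noindent{\bf Proof of Theorems 2 and 3:}
For (a), apply Mellin inversion and move the contour to any line $\sigma=\sigma_0$ slightly to the right of $9/10$. The Mellin transform of $\phi$ is $O(|t|^{-2d-1})$. So (\ref{F}), with $\e$ small in terms of $\sigma_0$, bounds the shifted integral by $O(X^{\sigma_0}Q^{12/5})$.

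For (b), put $\eta=1/(20d+1)$. We may assume $X\ge Q^{24}$, since otherwise the claim is trivial. We apply Landau's method to each term of (\ref{expand}) separately, as is done for cubic fields in \cite{BTT}.

For $T\ge2$, choose smooth functions $\psi_-\le1_{(0,1]}\le\psi_+$ on $(0,\infty)$. We take them equal to $1_{(0,1]}$ outside $[1-1/T,1+1/T]$, with $j$th derivatives $O(T^j)$. Near $s=1$ their Mellin transforms are $1/s+O(1/T)$. For $\e\le\sigma\le2$ these transforms are $O_j(|s|^{-1}(1+|t|/T)^{-j})$.

Take $n=5$ and $f\in\FF$. The Dirichlet series $\xi(s,f)$ has nonnegative coefficients. For $Y>0$, let $S_f(Y)$ be the sum of its coefficients up to $Y$, and put
\[M_f(Y)=\Res_{s=1}\,\xi(s,f)\,Y^s/s,\qquad U=\NN(f)Y^{1+\e},\qquad W=\NN(\hat f)Y^{-\e}.\]
Away from the zeros of $\BB$, Theorem~\ref{convex} says that
\begin{equation}\label{UW}
\xi(s,f)Y^s\ll(1+|t|)^{20d(1+\e-\sigma)}\,U^\theta W^{1-\theta}.
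\end{equation}
We claim that, with $\theta_1=1-\eta+2\e$,
\begin{equation}\label{landau}
S_f(Y)-M_f(Y)\ll U^{\theta_1}W^{1-\theta_1}.
\end{equation}

If $U\le W$, then $S_f(Y)\le U\le U^{\theta_1}W^{1-\theta_1}$. The same bound for $M_f(Y)$ follows from (\ref{UW}) on the circle $|s-1|=\e$.

If $U>W$, take $T=2(U/W)^\eta$. Bound $S_f(Y)$ above and below by the sums weighted with $\psi_\pm$, and move the contour to $\sigma=\e$. We estimate residues by (\ref{UW}) on circles of radius $\e$. The residue at $1$ is $M_f(Y)+O(U/T)$. The other poles have $\sigma\le9/10$, so they contribute $O(U(W/U)^{1/10-2\e})$, which is $O(U/T)$. The shifted integral is $O(T^{20d}W(U/W)^{2\e})$. This proves (\ref{landau}).

The right side of (\ref{landau}) equals $Y^{\sigma_1}\NN(f)^{\theta_1}\NN(\hat f)^{1-\theta_1}$, where $\sigma_1=1-\eta+O(\e)$ exceeds $9/10$. Write $c_f(s)=\sum_jc_{f,j}j^{-s}$. Apply (\ref{landau}) with $Y=X/j$, multiply by $c_{f,j}$, and sum over $f$ and $j$ using Lemma~\ref{holder}. The main terms may be summed under the integral over $|s-1|=\e$. We find that the coefficients of $E_5(s,\Sigma)$ up to $X$ have sum
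\[
\Res_{s=1}\,E_5(s,\Sigma)\,X^s/s+O\bigl(X^{1-\eta+O(\e)}Q^{24\eta}\bigr).
\]

The series $H$ also has nonnegative coefficients. We smooth it in the same way, but move the contour only to a line just to the right of $9/10$. By (\ref{H}), its coefficients up to $X$ have sum $\Res_{s=1}H(s)X^s/s$, with an error
\[
\ll X^\e\bigl(X/T+X^{9/10}(T^{6d}Q^9)^{1/10}\bigr).
\]
Take $T=2(X/Q^{24})^\eta$. Since $6d+10\le20d+1$, we have $T^{6d+10}Q^9\ll X$. So this error is $O(X^{1+\e}/T)=O(X^{1-\eta+\e}Q^{24\eta})$.

Now subtract the two formulas. The residues combine to give $c(\Sigma)X$, and (b) follows. $\Box$

\end{document}
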